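\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}

\title[Irrational Pontryagin numbers]{Irrational Pontryagin numbers under bounded covering geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rationality problem of Cheeger and Gromov for integrals of Pontryagin forms over complete manifolds of finite volume whose universal covers have bounded geometry. In dimension four these integrals are rational, by a theorem of Rong. We show that this fails in every dimension $4k \geq 8$. On one fixed manifold of finite topological type with fundamental group $\Z^2$, the Pontryagin numbers can be prescribed arbitrarily, subject only to the invariance of the signature. For $4k \geq 12$, a Pontryagin number takes all real values even on a cusped hyperbolic manifold, after a change of the metric in one torus cusp.
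\end{abstract}

\maketitle

\section{\bf Introduction and Main Results}

The Chern--Weil integrals which compute the Pontryagin numbers of a closed manifold also make sense on many open manifolds. Let $M$ be a connected oriented $4k$-manifold, and $g$ a complete metric on $M$ of bounded sectional curvature and finite volume. Let $\mathcal{P}_k$ be the space of real polynomials of cohomological degree $4k$ in the Pontryagin classes. Each $P \in \mathcal{P}_k$ gives a bounded $4k$-form $P(g)$, and hence a {\it geometric Pontryagin number}
$$
P(M, g) := \int_M P(g).
$$
By Thom's theorem, the dual of $\mathcal{P}_k$ is the real oriented bordism group $\Omega_{4k} \otimes \R$. We may therefore collect these numbers into one class
$$
[M, g] \in \Omega_{4k} \otimes \R .
$$
The {\it geometric signature} $\sigma(M, g)$ is the number given by Hirzebruch's polynomial $L_k$.

Cheeger and Gromov \cite{CG1} asked which real numbers arise in this way, and when they have a topological meaning. In general they can be irrational, already in dimension four. The theory of \cite{CG1, CG2} therefore rests on the additional hypothesis of {\it bounded covering geometry}. We call a metric {\it admissible} if it is complete, has bounded sectional curvature and finite volume, and its lift to the universal cover has positive injectivity radius. Cheeger and Gromov proved that
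\begin{equation}\label{CG}
\sigma(M, g) \ \text{ is the same for all admissible metrics $g$ on $M$,}
\end{equation}
and they raised the problem of rationality under this hypothesis. Their conjecture is usually stated for the signature and the associated limiting $\eta$-invariant. Rong proved it for limiting $\eta$-invariants of $3$-manifolds \cite{Ro1} and for signatures of $4$-manifolds \cite{Ro2}. Since $\mathcal{P}_1$ is spanned by $L_1$, this shows that the class $[M, g]$ of every admissible $4$-manifold is rational.

Our first result solves the rationality problem, in the negative, for every Pontryagin number which is not a multiple of the signature.

\begin{thmA}
For each $k \geq 2$, there is a compact simply connected $(4k-2)$-manifold $W$ with connected boundary such that $M = T^2 \times {\rm int}\, W$ satisfies
$$
\{\, [M, g] \ |\ g \text{ is admissible} \,\} = \ker \big( \sigma : \Omega_{4k} \otimes \R \rightarrow \R \big).
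$$
In particular, if $P \in \mathcal{P}_k$ is not a multiple of $L_k$, then $P(M, g)$ takes every real value as $g$ runs over the admissible metrics on $M$.
\end{thmA}

For example, for each $a \in \R$ the manifold $T^2 \times \R^2 \times \CP^2$ has an admissible metric with
$$
\int p_1^2 = 7a, \qquad \int p_2 = a .
$$
Theorem~A shows that (\ref{CG}) is the only general constraint on the variation of $[M, g]$. We make no claim about the rationality of the signature itself, which vanishes in these examples.

The closest earlier constructions are of two kinds. The irrational values of \cite{CG1} come from collapsing ends without bounded covering geometry. Januszkiewicz (see \cite[Section~1]{CG3}) used bundles of complex projective spaces to produce closed manifolds which collapse with bounded curvature and have non-zero Pontryagin numbers. Those numbers are integers, and they prevent the volume from tending to zero. We also twist a projective space along a collapsing torus. However, we do so on an end, with a holonomy which depends on $r-1$ variables while $r$ circles collapse. This difference of one makes the volume finite and leaves a free real parameter.

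The basic examples of admissible metrics are the locally symmetric spaces of non-compact type and finite volume. Their universal covers are contractible, while the manifolds of Theorem~A are built from projective spaces. One may then ask: ``Are the geometric Pontryagin numbers at least rational for all admissible metrics on a hyperbolic manifold?''

Our second result shows that they are not. Let $s_k \in \mathcal{P}_k$ be the integral polynomial which equals $\sum x_i^{2k}$ when $p_j$ is the $j$-th elementary symmetric function of the $x_i^2$.

\begin{thmB}
Let $k \geq 3$, and let $M$ be an oriented complete hyperbolic $4k$-manifold of finite volume which has a cusp with torus cross-section. For every $a \in \R$, there is an admissible metric $g$ on $M$, equal to the hyperbolic metric outside this cusp, such that
$$
s_k(M, g) = a .
$$
\end{thmB}

Every non-compact hyperbolic manifold of finite volume has a finite cover whose cusp cross-sections are tori \cite{MRS}.

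In Section~2, we compute the Pontryagin forms of a connection metric and attach a real bordism class to a circle action. In Section~3, we show that any real multiple of this class can be added to $[M, g]$ by changing the metric on an end, and we deduce Theorem~A. In Section~4, we construct a circle action with non-zero class on a $6$-dimensional submanifold of $\R^8$, and prove Theorem~B. We finish with applications to collapsing tori and to spin manifolds.

\section{\bf Pontryagin forms of connection metrics}

All manifolds are smooth and oriented. We write $S^1 = \R/\Z$ and $T^r = \R^r/\Z^r$. We will use the following criterion \cite[Sections~16--18]{MS}: classes $y_j \in \Omega_{4j} \otimes \R$, $j \geq 1$, with $s_j(y_j) \neq 0$ are free polynomial generators of $\Omega_{*} \otimes \R$.

Let $F$ be a closed $2d$-manifold with an $S^1$-action. Denote the generating vector field by $\xi$, and fix an invariant metric $g_F$.

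\begin{defi}
Let $(B, g_B)$ be a Riemannian manifold and $A$ a $1$-form on $B$. The {\it connection metric} $g_A$ on $B \times F$ is given by
$$
|(v, z)|^2_{g_A} := |v|^2_{g_B} + |z + A(v)\xi|^2_{g_F}, \qquad v \in TB,\ z \in TF .
$$
The projection to $B$ is a Riemannian submersion with totally geodesic fibers. Let $\nabla^V$ be the connection on the vertical bundle obtained by projecting the Levi-Civita connection of $g_A$. Let $\nabla^B$ be the Levi-Civita connection of $g_B$, pulled back to the horizontal bundle. We call $\nabla^B \oplus \nabla^V$ the {\it split connection}.
\end{defi}

For a function $f$ on $B$, the gauge transformation $(b, y) \mapsto (b, f(b) \cdot y)$ pulls $g_A$ back to $g_{A + df}$. The definition therefore extends to the $F$-bundle associated with any circle bundle with connection. In that case $dA$ is the curvature form, and it represents the Chern class up to sign.

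The next lemma is a special case of the Chern--Weil description of equivariant characteristic forms (cf.~\cite[Chapter~7]{BGV}).

\begin{lem}\label{fiber}
Let $Q$ be a Pontryagin polynomial of degree $2d + 2j$, $j \geq 0$. There is a constant $\kappa_Q(F)$, independent of $B$, $g_B$ and $A$, such that integration over the fiber gives the identity of forms
$$
\int_F Q(\nabla^V) = \kappa_Q(F)\, (dA)^j .
$$
\end{lem}

\begin{proof}
Let $\nabla^F$ and $R^F$ be the Levi-Civita connection and curvature of $g_F$, pulled back to $B \times F$, and set $J := \nabla^F \xi$. Along a fiber, $\nabla^V$ equals $\nabla^F$. Along the horizontal lift $v - A(v)\xi$ of a vector field $v$ on $B$, it is the Lie derivative, because the fibers are totally geodesic. Since $[\xi, Z] = \nabla^F_{\xi} Z - JZ$, we get
$$
\nabla^V = \nabla^F + A \otimes J .
$$
The Killing field $\xi$ satisfies $\nabla^F_z J = R^F(z, \xi)$. Hence the curvature of $\nabla^V$, evaluated on $(v, z)$ and $(v', z')$, is
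$$
R^F\big(z + A(v)\xi,\ z' + A(v')\xi\big) + dA(v, v')\, J .
$$
The first term is a purely vertical $2$-form, and the second is purely horizontal. Only the part of $Q(\nabla^V)$ of vertical degree $2d$ contributes to the fiber integral. Thus the lemma holds with $\kappa_Q(F)$ equal to the coefficient of $\tau^j$ in $\int_F Q(R^F + \tau J)$.
\end{proof}

\begin{defi}
Suppose that $2d + 2r = 4k$ with $r \geq 1$. We denote by $\kappa_r(F) \in \Omega_{4k} \otimes \R$ the linear functional $P \mapsto \kappa_P(F)$ on $\mathcal{P}_k$.
\end{defi}

Choose a circle bundle over $T^{2r}$ with $\int (dA)^r \neq 0$, and let $E_F \rightarrow T^{2r}$ be the associated $F$-bundle. The tangent bundle of $E_F$ is stably its vertical bundle. Lemma~\ref{fiber} then gives
\begin{equation}\label{torus}
[E_F] = \Big( \int_{T^{2r}} (dA)^r \Big)\, \kappa_r(F).
\end{equation}

We also recall the localization formula \cite{AB}. Let $\tau$ generate $H^2(BS^1; \Z)$. Suppose that the fixed points $q$ of $F$ are isolated, and let $e_q$ be the product of the weights at $q$, with the sign given by the orientation. Then
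\begin{equation}\label{loc}
\int_F \hat{y} = \sum_q \frac{\hat{y}|_q}{e_q\, \tau^d} \qquad \text{for all } \hat{y} \in H^*_{S^1}(F; \Q).
\end{equation}

\begin{prop}\label{kappa}
The classes $\kappa_r(F)$ have the following properties.

{\rm (1)} $\sigma(\kappa_r(F)) = 0$. If $N$ is a closed $4i$-manifold with the trivial action, then $\kappa_r(F \times N) = \kappa_r(F) \cdot [N]$.

{\rm (2)} If the fixed points are isolated, then $\kappa_r(F)$ depends only on the oriented isotropy representations at these points.

{\rm (3)} Let $S^1$ act linearly on $\CP^d$ with weights $(m_0, \dots, m_d)$, and let $d + r = 2k$. Then $s_k(\kappa_r(\CP^d))$ is a homogeneous polynomial of degree $r$ in the weights. Up to sign, its value at $(0, \dots, 0, 1)$ is
\begin{equation}\label{sk}
\binom{2k-1}{r} + (-1)^r d .
\end{equation}
\end{prop}

\begin{proof}
(1) The structure group of $E_F$ is connected, so the signature is multiplicative \cite{CHS} and $\sigma(E_F) = 0$. Also $E_{F \times N} = E_F \times N$. Both claims follow from (\ref{torus}).

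(2) By Lemma~\ref{fiber}, the equivariant integral of $P(TF)$ is $\pm \kappa_P(F)\tau^r$, with a sign depending only on $r$. Now apply (\ref{loc}).

(3) Here $E_F$ is the projectivization of $\bigoplus_i L^{m_i}$ for a line bundle $L$ over $T^{2r}$. Put $c = c_1(L)$ and $h = c_1(\mathcal{O}(1))$. Then
$$
\prod_i (h + m_i c) = 0, \qquad s_k(TE_F) = \sum_i (h + m_i c)^{2k}.
$$
Reducing the second expression by the first relation gives the first claim. For the weights $(0, \dots, 0, 1)$, the relation is $h^{d+1} = -ch^d$, so the fiber integral of $h^{d+i}$ is $(-c)^i$. The fiber integral of $d \cdot h^{2k} + (h + c)^{2k}$ is therefore $c^r$ times
$$
(-1)^r d + \sum_{i=0}^{r} (-1)^{r-i} \binom{2k}{i} = (-1)^r d + \binom{2k-1}{r}.
$$
This proves (\ref{sk}).
\end{proof}

\section{\bf Twisting a collapsed end}

Fix $r \geq 2$, and let $D := \{ u \in \R^{r-1} \ |\ |u| \leq 4 \}$. In this section we consider a connected $4k$-manifold of the form
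$$
M = M_0 \cup \big( [0, \infty) \times T^r \times Y \big), \qquad \partial M_0 = \{0\} \times T^r \times Y,
$$
where $Y$ is closed and connected. Let $\bar{g}$ be a metric on $M$. We assume that $M_0$ is compact or that $\bar{g}$ is admissible.

\begin{thm}\label{twist}
Let $F_1, \dots, F_{\ell}$ be closed simply connected $(4k - 2r)$-manifolds with $S^1$-actions. Assume that

{\rm (i)} $\pi_1(T^r) \rightarrow \pi_1(M)$ is injective, and

{\rm (ii)} $Y$ contains disjoint embedded copies of $D \times F_1, \dots, D \times F_{\ell}$.

\noindent
Then there is a smooth family of admissible metrics $g_a$, $a \in \R^{\ell}$, equal to $\bar{g}$ on $M_0$, such that
$$
[M, g_a] = [M, g_0] + \sum_{j=1}^{\ell} a_j\, \kappa_r(F_j).
$$
\end{thm}

Note that the copies in (ii) have codimension zero, and that the actions are not required to extend to $Y$.

\begin{proof}
\underline{Step 1. The metrics.}
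Fix invariant metrics $g_{F_j}$, and a metric $g_Y$ on $Y$ which equals $|du|^2 + g_{F_j}$ on each $D \times F_j$. Choose a smooth function $\psi : D \rightarrow [0, 1]$ with $\psi = 0$ for $|u| \leq 2$ and $\psi = 1$ for $|u| \geq 3$. Set
$$
w(t, u) := \psi(u) + (1 - \psi(u))\, e^{-t},
$$
so that $e^{-t} \leq w \leq 1$. On $B := [1, \infty) \times T^r \times D$, with coordinates $(t, x, u)$, put
$$
g_B := dt^2 + e^{-2t} |dx|^2 + w^{-2} |du|^2 .
$$
After reflecting $D$ in some of the embeddings, we may assume that each inclusion $B \times F_j \subset M$ preserves orientation.

Choose smooth functions $\theta_1, \dots, \theta_r$ supported in $\{|u| < 1\}$ as follows. For $2 \leq i \leq r$, let $\theta_i = u_{i-1}$ on $\{|u| \leq 1/2\}$. Let $\theta_1$ be supported in $\{|u| < 1/2\}$ and have non-zero integral. Let $\beta(t)$ be smooth, with $\beta = 0$ for $t \leq 2$ and $\beta = 1$ for $t \geq 3$. Define
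$$
A_j := \beta(t) \Big( a_j \theta_1(u)\, dx_1 + \sum_{i=2}^{r} \theta_i(u)\, dx_i \Big).
$$
The form $(dA_j)^r$ vanishes for $t \geq 3$, since $\dim D = r - 1$. By Stokes' theorem,
$$
\int_B (dA_j)^r = \pm\, r!\, a_j \int_D \theta_1\, d\theta_2 \wedge \dots \wedge d\theta_r = \pm\, r!\, a_j \int_D \theta_1\, du .
$$
We multiply $\theta_1$ by a constant so that
\begin{equation}\label{charge}
\int_B (dA_j)^r = a_j .
\end{equation}

On $B \times F_j$, let $g_a$ be the connection metric $g_{A_j}$. On the rest of $\{t \geq 1\}$, let
\begin{equation}\label{plain}
g_a := dt^2 + e^{-2t}|dx|^2 + g_Y .
\end{equation}
The two formulas agree for $3 \leq |u| \leq 4$. For $t \leq 2$ they do not involve $a$, and they make sense down to $t = 0$. On $\{0 \leq t \leq 1\}$ we pass from $\bar{g}$ to this metric by a convex combination with a cut-off function of $t$.

The metric $g_a$ is complete, because $|dt| = 1$ for $t \geq 1$ and the slices $N_t := \{t\} \times T^r \times Y$ are compact. The volume form of a connection metric does not depend on $A$. Hence
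\begin{equation}\label{vol}
{\rm Vol}(N_t) \leq C e^{-rt} e^{(r-1)t} = C e^{-t},
\end{equation}
and $g_a$ has finite volume.

\smallskip
\noindent
\underline{Step 2. Uniform charts.}
Fix $a$, and lift $g_a$ to $\hat{E} := [1, \infty) \times \R^r \times Y$. We construct charts of fixed size around the points with coordinates $t_0 \geq 4$ and $x_0 \in \R^r$. In these charts the metric will be uniformly equivalent to a fixed metric, with all derivatives uniformly bounded.

If the $Y$-component of the point lies outside the sets $\{|u| \leq 7/2\} \times F_j$, it is enough to substitute $t = t_0 + s$ and $x = x_0 + e^{t_0}\bar{x}$ in (\ref{plain}).

Otherwise, let $u_0$ be its $D$-component, and put $w_0 := w(t_0, u_0)$. For $t \geq 3$, write $A_j = \phi(u) \cdot dx$ with $\phi : D \rightarrow \R^r$. For a small $\delta \leq 1/2$, consider the embedding
$$
\Phi(s, \bar{x}, \bar{u}, y) := \Big( t_0 + s,\ x_0 + e^{t_0}\bar{x},\ u_0 + w_0 \bar{u},\ \big( - e^{t_0} \phi(u_0) \cdot \bar{x} \big) \cdot y \Big)
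$$
of $\{|s|, |\bar{x}|, |\bar{u}| \leq \delta\} \times F_j$ into $\hat{E}$. The last component is a gauge transformation. Thus $\Phi^* g_a$ is the connection metric with base metric and $1$-form
$$
ds^2 + e^{-2s}|d\bar{x}|^2 + \bar{w}^{-2}|d\bar{u}|^2, \qquad
\bar{A} = e^{t_0} \big( \phi(u_0 + w_0 \bar{u}) - \phi(u_0) \big) \cdot d\bar{x},
$$
where $\bar{w} := w(t_0 + s, u_0 + w_0\bar{u})/w_0$.

We have $|\partial_t^i w| \leq w$ for all $i$, and all partial derivatives of $w$ are bounded. It follows that $1/2 \leq \bar{w} \leq 2$ for a fixed small $\delta$. Moreover,
$$
|\partial_s^i \bar{w}| \leq 2, \qquad
|\partial_s^i \partial_{\bar{u}}^{\alpha} \bar{w}| = w_0^{|\alpha| - 1}\, |\partial_t^i \partial_u^{\alpha} w| \leq C_{i, \alpha} \quad \text{for } |\alpha| \geq 1 .
$$
If $|u_0| \geq 2$, then $\bar{A} = 0$. If $|u_0| \leq 2$, then $e^{t_0} = 1/w_0$, so the coefficients of $\bar{A}$ are difference quotients of $\phi$. They are uniformly bounded, together with all their derivatives. This gives the required charts.

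Consequently, $g_a$ has bounded curvature, and the injectivity radius of $\hat{E}$ has a positive lower bound on $\{t \geq 4\}$.

\smallskip
\noindent
\underline{Step 3. The universal cover.}
Suppose that the universal cover of $(M, g_a)$ has injectivity radius zero. Since the curvature is bounded, there are then arbitrarily short non-constant geodesic loops which are contractible in $M$. By our assumption on $M_0$ and $\bar{g}$, their base points satisfy $t \rightarrow \infty$.

A sufficiently short loop of this kind stays either in some $B \times F_j$, or in the region where (\ref{plain}) holds. In the first case its projection to $Y$ is contractible because $D \times F_j$ is simply connected. In the second case the projection is short for $g_Y$, and so is again contractible. Thus the class of the loop in $\pi_1(T^r \times Y)$ belongs to $\pi_1(T^r)$, and it is trivial by (i). The loop therefore lifts to a geodesic loop in $\hat{E}$, contrary to Step~2. Hence $g_a$ is admissible.

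\smallskip
\noindent
\underline{Step 4. The Pontryagin numbers.}
Let $\nabla$ be the Levi-Civita connection of $g_a$. Let $\nabla'$ be the split connection on each $B \times F_j$, and let it equal $\nabla$ elsewhere. This is a smooth connection, since $g_{A_j}$ is a product metric for $t \leq 2$ and for $|u| \geq 1$.

For $P \in \mathcal{P}_k$, we have $P(\nabla) - P(\nabla') = d\Theta$. The transgression form $\Theta$ is supported in $\{t \geq 2\}$. It is a universal polynomial in $\nabla - \nabla'$, the covariant derivative of this tensor, and the curvature of $\nabla$. The charts $\Phi$ map fibers to fibers, so they pull $\nabla$ and $\nabla'$ back to the Levi-Civita and split connections of $g_{\bar{A}}$. Hence $\Theta$ is bounded, by Step~2. By (\ref{vol}), $\int_{N_t} \Theta \rightarrow 0$, and so
$$
P(M, g_a) = \int_M P(\nabla').
$$

Outside the sets $B \times F_j$, the integrand does not depend on $a$. On $B \times F_j$, the Whitney sum formula gives
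$$
P(\nabla') = P(\nabla^V) + \sum_{\nu} Q'_{\nu}(\nabla^B) \wedge Q''_{\nu}(\nabla^V), \qquad \deg Q'_{\nu} > 0 .
$$
By Lemma~\ref{fiber}, the fiber integral of $Q''_{\nu}(\nabla^V)$ is zero or a multiple of $(dA_j)^i$ with $i < r$. Each term of $(dA_j)^i$ contains exactly $i$ of the differentials $dx_1, \dots, dx_r$. On the other hand, all translations of $T^r$ and the reflections in each coordinate of $T^r$ are isometries of $g_B$. They preserve $Q'_{\nu}(\nabla^B)$, which therefore contains none of these differentials. A non-zero form of top degree on $B$ contains all $r$ of them. So the sum over $\nu$ contributes nothing.

Lemma~\ref{fiber} and (\ref{charge}) now give
$$
\int_{B \times F_j} P(\nabla') = \kappa_P(F_j) \int_B (dA_j)^r = a_j\, \kappa_P(F_j),
$$
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Take $r = 2$. For $j \geq 2$, let $S^1$ act on $\CP^{2j-2}$ with weights $(0, \dots, 0, 1)$, and set $y_j := \kappa_2(\CP^{2j-2})$. By Proposition~\ref{kappa},
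$$
\sigma(y_j) = 0, \qquad \pm s_j(y_j) = \binom{2j-1}{2} + 2j - 2 \neq 0 .
$$
Hence $\Omega_* \otimes \R$ is the polynomial ring on $[\CP^2], y_2, y_3, \dots$. In degree $4k$, the only monomial with non-zero signature is $[\CP^2]^k$. It follows that $\ker \sigma$ is spanned by the classes
$$
y_j \cdot [N] = \kappa_2(\CP^{2j-2} \times N), \qquad 2 \leq j \leq k,
$$
where $N$ runs over the products of spaces $\CP^{2i}$ with $\dim N = 4(k - j)$. Let $F_1, \dots, F_{\ell}$ be these manifolds $\CP^{2j-2} \times N$, and let $W$ be the boundary connected sum
$$
W := (D^2 \times F_1)\ \natural\ \cdots\ \natural\ (D^2 \times F_{\ell}).
$$
It is simply connected. Its boundary $Y$ is the connected sum of the manifolds $S^1 \times F_i$, and contains disjoint copies of $[-4, 4] \times F_i$. So Theorem~\ref{twist} applies to $M = T^2 \times {\rm int}\, W$, with $M_0$ compact.

Choose $\bar{g}$ to be the product of $|dx|^2$ and a metric on ${\rm int}\, W$. For $a = 0$, the forms $A_j$ do not contain $dx_1$. Thus $x_1 \mapsto -x_1$ is an orientation-reversing isometry of $g_0$, and $[M, g_0] = 0$. The classes $[M, g_a]$ therefore fill $\ker \sigma$. Conversely, (\ref{CG}) gives $\sigma(M, g) = \sigma(M, g_0) = 0$ for every admissible $g$.

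Finally, a linear functional $P$ which vanishes on the hyperplane $\ker \sigma$ is a multiple of $L_k$. This proves the last assertion.
\end{proof}

For $k = 2$, we have $W = D^2 \times \CP^2$ and $45 L_2 = 7p_2 - p_1^2$. This is the example given in the introduction.

\begin{rmk}
For $a$ in a bounded set, the bounds on the curvature, the volume and the injectivity radius of the universal cover are uniform. However, the tensor $\partial g_a / \partial a_j$ is unbounded on the end, where its norm grows like $e^t$. This compensates exactly for the decay (\ref{vol}), and explains why the usual transgression argument does not make $[M, g_a]$ constant.
\end{rmk}

\section{\bf Hyperbolic manifolds and further examples}

To apply Theorem~\ref{twist} to a torus cusp, we need a fiber which embeds in a torus with trivial normal bundle. This excludes the projective spaces used above. We obtain a suitable fiber from $\CP^3$ by one equivariant surgery away from the fixed points.

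\begin{prop}\label{six}
Let $m \geq 3$ be odd, and let $S^1$ act on $X = \CP^3$ with weights $(m_0, m_1, m_2, m_3) = (0, 1, 2, m)$. There is a closed simply connected $6$-manifold $F$ with an $S^1$-action such that

{\rm (1)} $F$ has four fixed points, with the same oriented isotropy representations as $X$;

{\rm (2)} $F \times D^2$ embeds in $\R^8$.
\end{prop}

\begin{proof}
\underline{Step 1. The surgery.}
The differences of any three of the weights have greatest common divisor one. Hence the action is free on the complement $X^{\circ}$ of the six coordinate lines. A generic projective line lies in $X^{\circ}$. Its projection to the $5$-manifold $X^{\circ}/S^1$ is homotopic to an embedded sphere $\Sigma$. We take $\Sigma$ transverse to the image of a coordinate hyperplane $H \subset X$.

Lifting the homotopy, we obtain a section of the circle bundle over $\Sigma$ which generates $H_2(X; \Z)$. Since $X$ is spin, the normal bundle of $\Sigma$ has $w_2 = 0$. It has rank three, and so is trivial. Thus $X^{\circ}$ contains an invariant copy of $S^1 \times S^2 \times D^3$, with the action on the first factor. Let $C$ be the closure of its complement in $X$, and set
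$$
F := C \cup_{S^1 \times S^2 \times S^2} (S^1 \times D^3 \times S^2).
$$
The action extends freely over the new piece, so (1) holds.

The manifold $C$ is simply connected, since we removed a tube of codimension three. By van Kampen's theorem, so is $F$. Let $\lambda, \mu \in H_2(C; \Z)$ be the classes of the first and second $S^2$-factors of $\partial C$. Since $H_3(X) = 0$, the Thom isomorphism gives an exact sequence
$$
0 \rightarrow H_3(X, C) = \Z \rightarrow H_2(C) \rightarrow H_2(X) \rightarrow 0 .
$$
Here $1 \mapsto \pm\mu$, and $\lambda$ maps to a generator. Thus $H_2(C) = \Z\lambda \oplus \Z\mu$. The sequence of the pair $(F, C)$ then gives $H_2(F) = H_2(C)/\Z\lambda = \Z\mu$.

The sphere representing $\mu$ has trivial normal bundle, so $F$ is spin. By Poincar\'e duality, the homology of $F$ is torsion-free. Finally, $\chi(F) = 4$ by (1), so $H_3(F) = 0$.

\smallskip
\noindent
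\underline{Step 2. The vanishing of $p_1(F)$.}
Let $y \in H^2(F; \Z)$ satisfy $y(\mu) = 1$. As $F$ is simply connected, $y$ extends to a class $\hat{y} \in H^2_{S^1}(F; \Q)$. Let $q_0, \dots, q_3$ be the fixed points, and put $z_i := m_i - \frac{1}{4}\sum_j m_j$. Up to a common sign, the product of the weights at $q_i$ is $e_i := \prod_{j \neq i}(z_i - z_j)$. By Lagrange interpolation,
\begin{equation}\label{lag}
\sum_i \frac{z_i^l}{e_i} = 0 \quad (l = 0, 1, 2), \qquad
\sum_i \frac{z_i^3}{e_i} = 1, \qquad
\sum_i \frac{z_i^4}{e_i} = \sum_i z_i = 0 .
\end{equation}
The $z_i$ are distinct, so we can write
$$
\hat{y}|_{q_i} = (b_0 + b_1 z_i + b_2 z_i^2 + b_3 z_i^3)\, \tau, \qquad b_l \in \Q .
$$
The integrals of $\hat{y}$ and $\hat{y}^2$ over $F$ vanish for reasons of degree. By (\ref{loc}) and (\ref{lag}), this means that
$$
b_3 = 0, \qquad b_1 b_2 = 0 .
$$

We claim that $b_2 \neq 0$. Suppose otherwise. The equivariant hyperplane class $\hat{h}$ of $X$ restricts to $\pm m_i \tau$ at $q_i$, with a common sign. Subtracting a linear combination of $\hat{h}|_C$ and $\tau$ from $\hat{y}|_C$, we get a class $\hat{y}' \in H^2_{S^1}(C; \Q)$ which vanishes on the fixed set $Z := \{q_0, \dots, q_3\}$. Its image $y' \in H^2(C; \Q)$ satisfies $y'(\mu) = 1$, because $\mu$ bounds in $X$. The isotropy groups on $C - Z$ are finite, so
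$$
H^2_{S^1}(C, Z; \Q) \cong H^2(C/S^1, Z; \Q).
$$
Hence $y'$ is pulled back from $C/S^1$. On the other hand, $H/S^1$ is an oriented $3$-cycle in $X/S^1$, since the non-free orbits in $H$ form a set of dimension at most one in the quotient. Its intersection number with $\Sigma$ is that of $H$ with a line, up to sign. So the boundary of $(H \cap C)/S^1$ represents the image of $\pm\mu$. Thus $\mu$ maps to zero in $H_2(C/S^1; \Q)$, and $y'(\mu) = 0$. This contradiction proves the claim.

It follows that $b_1 = 0$. The equivariant first Pontryagin class restricts at $q_i$ to
$$
\sum_j (z_j - z_i)^2\, \tau^2 = \Big( 4z_i^2 + \sum_j z_j^2 \Big) \tau^2 .
$$
Using (\ref{loc}) and (\ref{lag}) once more, we get
$$
\int_F p_1(F) \cup y = \pm \sum_i \frac{\big(4z_i^2 + \sum_j z_j^2\big)(b_0 + b_2 z_i^2)}{e_i} = 0 .
$$
Since $H^4(F; \Z) \cong \Z$ is dual to $\Z y$, we conclude that $p_1(F) = 0$.

\smallskip
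\noindent
\underline{Step 3. The embedding.}
We now use Wall's description of $6$-manifolds. By \cite[Theorem~2]{Wa}, a closed simply connected spin $6$-manifold with torsion-free homology and $H_3 = 0$ is obtained from $S^6$ by surgery on a framed link of $3$-spheres. The number of components is its second Betti number. Hence $F = \partial V$, where $V$ is $D^7$ with one $4$-handle attached. Since $H^4(V, F) \cong H_3(V) = 0$, Step~2 gives $p_1(V) = 0$.

After rounding corners, $V \times [0, 1]$ is $D^8$ with one $4$-handle attached. Every embedding of $S^3$ in $S^7$ is isotopic to the standard one \cite{Ha}. So $V \times [0, 1]$ is the disc bundle of an oriented vector bundle of rank four over $S^4$. This bundle has $p_1 = 0$. Its Euler number is also zero, because the intersection form of $V \times [0, 1]$ vanishes. These two invariants classify such bundles, and therefore
$$
V \times [0, 1] \cong S^4 \times D^4 \subset \R^8 .
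$$
The product of a collar of $F$ in $V$ with $[0, 1]$ contains $F \times D^2$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~B]
Put $r := 2k - 3 \geq 3$. For the weights $(0, 1, 2, m)$, Proposition~\ref{kappa}(3) shows that $s_k(\kappa_r(\CP^3))$ is a polynomial in $m$. Its coefficient of $m^r$ is
$$
\pm \Big( \binom{2k-1}{2} - 3 \Big) \neq 0 .
$$
Choose an odd $m \geq 3$ at which this polynomial does not vanish, and let $F$ be given by Proposition~\ref{six}. By Proposition~\ref{kappa}(2), $s_k(\kappa_r(F)) \neq 0$.

Write the cusp as $[0, \infty) \times T^r \times Y$ with $Y = T^{2k+2}$. Its fundamental group injects into $\pi_1(M)$. The torus $Y$ contains an open set diffeomorphic to $\R^8 \times \R^{2k-6}$, and hence a copy of $D^{2k-4} \times F$. Since $2k - 4 = r - 1$, Theorem~\ref{twist} applies with $\bar{g}$ the hyperbolic metric. It gives admissible metrics $g_b$, $b \in \R$, which are hyperbolic outside the cusp and satisfy
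$$
s_k(M, g_b) = s_k(M, g_0) + b\, s_k(\kappa_r(F)).
$$
The right-hand side takes every real value.
\end{proof}

We end with two further consequences of Theorem~\ref{twist}.

\medskip
\noindent
\underline{\bf 1.}\quad
Let $N$ be a closed $(4k-1)$-manifold, and let $P \in \mathcal{P}_k$ have integer coefficients. Each metric $\gamma$ on $N$ has a Cheeger--Simons invariant $\hat{P}(N, \gamma) \in \R/\Z$ \cite{CS}. A family $\gamma_t$ is a {\it volume collapse with bounded covering geometry} if ${\rm Vol}(N, \gamma_t) \rightarrow 0$, while the curvatures stay bounded and the injectivity radii of the universal covers stay bounded away from zero. For such collapses, the limiting $\eta$-invariant depends only on $N$ \cite{CG2}. The other secondary invariants behave differently, even on a torus.

\begin{prop}
Let $N = T^3 \times \CP^2$ if $k = 2$, and $N = T^{4k-1}$ if $k \geq 3$. Every element of $\R/\Z$ is the limit of $\hat{s}_k(N, \gamma_t)$ along some volume collapse $\gamma_t$ with bounded covering geometry.
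\end{prop}

\begin{proof}
Write $N = T^r \times Y$ and choose $F$ as in the proof of Theorem~A for $k = 2$, or of Theorem~B for $k \geq 3$. Let $\gamma_{a,t}$ be the metric induced by $g_a$ on the slice $N_t$. By (\ref{vol}) and the charts of Step~2 in the proof of Theorem~\ref{twist}, this is a volume collapse with bounded covering geometry. The same charts show that the second fundamental forms of the slices are bounded. We have
$$
\hat{s}_k(N, \gamma_{a,T}) - \hat{s}_k(N, \gamma_{a,1}) \equiv \int_{\{1 \leq t \leq T\}} s_k(g_a) + \varepsilon(T) - \varepsilon(1) \pmod{\Z},
$$
where $\varepsilon(t)$ is the integral over $N_t$ of a universal polynomial in the second fundamental form and the curvature. By (\ref{vol}), $\varepsilon(T) \rightarrow 0$. The terms at $t = 1$ do not depend on $a$. Hence the limit as $T \rightarrow \infty$ exists, and it equals a constant plus $a\, s_k(\kappa_r(F))$. Since $s_k(\kappa_r(F)) \neq 0$, every value occurs.
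\end{proof}

\noindent
\underline{\bf 2.}\quad
The manifolds of Theorem~A are not spin. For spin manifolds, our construction gives a statement in which the signature is replaced by the universal elliptic genus $\varphi$. We use two facts from Ochanine's paper \cite{Oc}. First, $\varphi$ maps $\Omega_* \otimes \R$ onto a polynomial ring with two generators, of degrees $4$ and $8$. Second, it vanishes on projectivizations of complex vector bundles of even rank.

\begin{prop}
For each $k \geq 3$, there is a spin $4k$-manifold $M$ of finite topological type, with $\pi_1(M) = \Z^3$, such that every class in $\Omega_{4k} \otimes \R$ with vanishing elliptic genus equals $[M, g]$ for an admissible metric $g$.
\end{prop}

\begin{proof}
Take $r = 3$. For $j \geq 3$, let $S^1$ act on the spin manifold $\CP^{2j-3}$ with weights $(0, \dots, 0, 1)$, and set $y'_j := \kappa_3(\CP^{2j-3})$. By (\ref{torus}), $\varphi(y'_j) = 0$. By (\ref{sk}),
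$$
\pm s_j(y'_j) = \binom{2j-1}{3} - (2j - 3) \neq 0 .
$$
The quotient of $\Omega_* \otimes \R$ by the ideal $(y'_3, y'_4, \dots)$ is therefore a polynomial ring on generators of degrees $4$ and $8$. Comparing dimensions in each degree, we see that this ideal is $\ker \varphi$.

The K3 surface and the quaternionic projective spaces generate $\Omega_* \otimes \R$. So in degree $4k$, the space $\ker \varphi$ is spanned by finitely many classes $\kappa_3(F_i)$, where each $F_i$ is the product of some $\CP^{2j-3}$ with a simply connected spin manifold. Let $W$ be the boundary connected sum of the manifolds $D^3 \times F_i$, and set $M := T^3 \times {\rm int}\, W$. Theorem~\ref{twist} applies, and $[M, g_0] = 0$ by the same reflection as in the proof of Theorem~A. Hence the classes $[M, g_a]$ fill $\ker \varphi$ in degree $4k$.
\end{proof}

\end{document}
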